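\documentclass[a4paper,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,mathtools}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bk}{\mathbf{k}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\Qbar}{\overline{\mathbf{Q}}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
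\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\N}{\mathsf{N}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Nklt}{Nklt}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\id}{id}

\begin{document}

\title[Dynamical Mordell--Lang for abelian group actions]{The dynamical Mordell--Lang problem for curves under abelian groups of automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a finitely generated abelian group of automorphisms of a projective variety in characteristic zero.
We show that a curve can meet a $G$-orbit infinitely often only inside a subsystem of zero entropy.
In the absence of such subsystems, this answers the higher rank dynamical Mordell--Lang question of Ghioca, Tucker and Zieve for curves, in every dimension and every rank.
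The proof combines canonical heights with a positivity theorem for subvarieties in which an orbit is Zariski dense.
It also applies to subvarieties of Picard number one and to smooth Fano subvarieties.
\end{abstract}

\maketitle

\section{Introduction}
\label{section:intro}

The Mordell--Lang theorem of Faltings \cite{Fal94} and Vojta \cite{Voj96} describes the intersection of a subvariety of a semiabelian variety with an orbit of a finitely generated group of translations.
Ghioca, Tucker and Zieve \cite[Question~1.6]{GTZ12} asked to what extent translations can be replaced by other commuting maps.
Let $G$ be a finitely generated commutative semigroup of endomorphisms of a complex variety $X$, let $x\in X$, and let $V\subseteq X$ be a subvariety.
Their question is whether $V\cap Gx$ is the image of $x$ under a finite union of cosets of subsemigroups of $G$.

For a single map this is the dynamical Mordell--Lang conjecture, which Bell, Ghioca and Tucker \cite{BGT10} proved for \'etale maps, and in particular for automorphisms.
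In higher rank, the answer is positive for lines in affine space under coordinatewise actions of nonlinear polynomials \cite{GTZ12}, and for several classes of endomorphisms of semiabelian varieties \cite{GTZ11}.
It is negative in general \cite{GTZ11}, and Scanlon and Yasufuku \cite{SY14} showed that the return sets can be as complicated as the solution sets of exponential-polynomial equations.
It is already negative for a curve and two commuting automorphisms of a projective surface (see Example~\ref{ex:parabola}).
The problem is therefore to determine where infinite intersections can come from.

The positive results in higher rank just mentioned depend on a product structure or on a group law.
Here we consider automorphisms of an arbitrary projective variety, and we show that infinite intersections with curves always come from zero entropy.
Recall that an automorphism $g$ of a projective variety $Y$ has \emph{zero entropy} if the spectral radius $\lambda_1(g)$ of $g^*$ on the real N\'eron--Severi space is $1$, and \emph{positive entropy} otherwise.
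A group has zero entropy on $Y$ if each of its elements does.

We work over an algebraically closed field $\bk$ of characteristic zero.
Varieties and curves are irreducible, and points are $\bk$-points.
The following is the main theorem; Theorem~\ref{thm:A-full} extends it to certain subvarieties of higher dimension.

\begin{theorem}
\label{thm:A}
Let $X$ be a projective variety, $G\leq\Aut(X)$ a finitely generated abelian group, $x\in X$ a point, and $C\subseteq X$ a curve.
Then there are points $x_1,\dots,x_m\in C\cap Gx$ and subgroups $H_1,\dots,H_m\leq G$, with $m\geq 0$, such that:
\begin{enumerate}
\item all but finitely many points of $C\cap Gx$ lie in $H_1x_1\cup\dots\cup H_mx_m$;
\item the Zariski closure $Y_i$ of $H_ix_i$ is irreducible and contains $C$;
\item $H_i$ has zero entropy on $Y_i$.
\end{enumerate}
\end{theorem}

Nothing is assumed about the dimension or the singularities of $X$, the rank of $G$, or the higher dynamical degrees of its elements.

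\begin{remark}
The proof has an arithmetic part and a geometric part.
The arithmetic part uses the common nef eigenclasses of Dinh and Sibony \cite{DS04} and their canonical heights \cite{CS93}, on which the group acts through characters, as shown by Hu and Zhong \cite{HZ23}.
If all these classes have positive degree on $C$, then an element sending $x$ to a point of $C$ of large height expands all of them, and no automorphism can do so.
Comparing heights on a curve in this way goes back to Demjanenko and Manin (see \cite[\S5.2]{Ser97}).
Xie and Yang \cite{XY25} used such a comparison for a single endomorphism, under a condition on its dynamical degrees.

The main difficulty is that an eigenclass might have degree zero on $C$.
A nef class is zero if general pairs of points are joined by connected curves of degree zero (see \cite{BCE02}).
But we only have the countably many translates of $C$, and a nef divisor can vanish on infinitely many curves none of which moves \cite{LO16}.
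In Theorem~\ref{thm:positivity} we use the many intersections between these translates, which are forced by commutativity, together with the method of Angehrn and Siu \cite{AS95} for cutting down log canonical centers.
\end{remark}

Theorem~\ref{thm:A} reduces finiteness for the whole group to a condition on its individual elements.

\begin{corollary}
\label{cor:finite}
Let $X$, $G$ and $x$ be as in Theorem~\ref{thm:A}.
Suppose that every $g\in G\setminus\{\id\}$ has positive entropy on every $g$-invariant subvariety of positive dimension through $x$.
Then $C\cap Gx$ is finite for every curve $C\subseteq X$.
\end{corollary}

For example, the hypothesis holds if all nontrivial elements have positive entropy on $X$ and none of them preserves a proper subvariety of positive dimension through $x$.
Some further cases are listed next.
Over $\Qbar$, we write $\alpha_g(x)=\lim_{m\to\infty}h(g^mx)^{1/m}$ for the arithmetic degree, where $h\geq 1$ is an ample height.

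\begin{corollary}
\label{cor:cases}
Let $X$, $G$ and $x$ be as in Theorem~\ref{thm:A}.
The orbit $Gx$ meets every curve in a finite set in each of the following cases.
\begin{enumerate}
\item Every $g\in G\setminus\{\id\}$ is amplified, i.e., $g^*L-L$ is ample for some line bundle $L$.
\item $\bk=\Qbar$ and $\alpha_g(x)>1$ for every $g\in G\setminus\{\id\}$.
\item $\bk=\Qbar$, $X$ is smooth of dimension $n\geq 2$, all nontrivial elements of $G\cong\bZ^{n-1}$ have positive entropy, and $x$ lies outside a proper closed subset depending only on $G$.
\end{enumerate}
\end{corollary}

Section~\ref{section:prelim} collects what we need about singularities of pairs and about heights.
In Section~\ref{section:construction} we construct the subvarieties $Y_i$ and prove the positivity theorem.
Section~\ref{section:heights} contains the height argument and the proofs of the results above.

\begin{remark}[On the scope of Theorem~\ref{thm:A}]
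We do not treat non-invertible maps or arbitrary subvarieties of higher dimension.
Nor do we describe the intersections inside the subsystems of zero entropy.
That problem contains the Mordell--Lang theorem for curves, which we neither use nor reprove, and Example~\ref{ex:parabola} shows that cosets do not suffice to answer it.
\end{remark}

\section{Preliminaries}
\label{section:prelim}

For a projective variety $Y$, let $\N^1(Y)_\bR$ be the space of $\bR$-Cartier divisors modulo numerical equivalence $\equiv$.
For $g\in\Aut(Y)$ and any nef and big divisor $A$, one has
\[
\lambda_1(g)=\lim_{m\to\infty}\big((g^m)^*A\cdot A^{\dim Y-1}\big)^{1/m}.
\]
Hence $\lambda_1(g)$ does not change on an equivariant resolution of $Y$.
Such a resolution exists, and can be chosen projective and an isomorphism over the smooth locus \cite[Chapter~3]{Kol07}.
Since $g^*$ is an automorphism of a lattice, it has determinant $\pm1$, so $\lambda_1(g)>1$ if and only if $\lambda_1(g^{-1})>1$.

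We shall also use the following classical fact, which is proved by taking cones.
A closed subset of projective space of pure dimension and of degree at most $r$ is a set-theoretic intersection of hypersurfaces of degree $r$.

\subsection{Singularities of pairs}

In this subsection, $Y$ is a smooth projective variety of dimension $d$, $A$ is a very ample divisor, and $\Delta$ is an effective $\bQ$-divisor on $Y$.
Our references are \cite{Kol97} and \cite[Chapters~9 and 10]{Laz04}.

Let $\mu\colon Y'\to Y$ be a log resolution of $\Delta$, and let $a(E,\Delta)$ denote the log discrepancy of a prime divisor $E\subset Y'$.
We say that $\Delta$ is \emph{klt} (resp.\ \emph{lc}) at $q\in Y$ if $a(E,\Delta)>0$ (resp.\ $\geq0$) whenever $q\in\mu(E)$.
The closed set $\Nklt(\Delta)$ of points where $\Delta$ is not klt is the zero set of the multiplier ideal $\cJ(\Delta)$.
By an \emph{lc center} of $\Delta$ we mean a subvariety $\mu(E)$ with $a(E,\Delta)=0$, for some log resolution $\mu$.
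If $\Delta$ is lc at $q$, then $(1-\varepsilon)\Delta$ is klt at $q$ for $0<\varepsilon<1$.
If $\Delta$ is not lc at $q$, then neither is $(1-\varepsilon)\Delta$ for small $\varepsilon$.
All such auxiliary coefficients are taken to be rational.

\begin{theorem}[{\cite[Proposition~9.4.26 and \S9.5.D]{Laz04}}]
\label{thm:multiplier}
The following hold.
\begin{enumerate}
\item If $M$ is an integral divisor and $M-\Delta$ is ample, then $\cO_Y(K_Y+dA+M)\otimes\cJ(\Delta)$ is globally generated.
\item Log canonical thresholds are lower semicontinuous.
Thus, for an algebraic family of effective $\bQ$-divisors $\Delta_t$ and points $q_t$ on $Y$, the set of $t$ such that $\Delta_t$ is not lc at $q_t$ is closed.
\end{enumerate}
\end{theorem}

The next two lemmas are forms of the inductive step of Angehrn and Siu \cite{AS95}; see also \cite[\S6]{Kol97}.
We prove the exact statements that we need.

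\begin{lemma}
\label{lemma:tie}
Let $F\subseteq\Nklt(\Delta)$ be a finite set containing a point at which $\Delta$ is lc.
Then there are a nonempty subset $\Omega\subseteq F$, a subvariety $Z$ with $\Omega\subseteq Z\subseteq\Nklt(\Delta)$, and an effective divisor $\Gamma$ such that, for every $\eta>0$:
\begin{enumerate}
\item $\Delta+\eta\Gamma$ is lc at every point of $\Omega$ and at no point of $F\setminus\Omega$;
\item $Z$ is an lc center of $\Delta+\eta\Gamma$.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix a log resolution $\mu$, and let $\cE$ be the finite set of prime divisors on it with $a(E,\Delta)\leq0$.
For $q\in F$, the set $\cE(q)=\{E\in\cE: q\in\mu(E)\}$ is nonempty.
Among the points of $F$ at which $\Delta$ is lc, choose $p$ with $\cE(p)$ minimal for inclusion.
Put $\Omega=\{q\in F:\cE(q)=\cE(p)\}$.
If $\cE(q)\subseteq\cE(p)$, then $\Delta$ is lc at $q$, and so $q\in\Omega$ by minimality.
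Therefore the closed set
\[
W=\bigcup_{E\in\cE\setminus\cE(p)}\mu(E)
\]
contains $F\setminus\Omega$ and is disjoint from $\Omega$.
Take for $\Gamma$ an effective divisor containing $W$ and disjoint from $\Omega$, and put $Z=\mu(E)$ for any $E\in\cE(p)$.
Adding $\eta\Gamma$ changes nothing near $\Omega$, and it makes the log discrepancy of every member of $\cE\setminus\cE(p)$ negative.
\end{proof}

\begin{lemma}
\label{lemma:cut}
Let $Z$ be an lc center of $\Delta$ of dimension $e\geq1$, and let $q_1,\dots,q_n\in Z$.
Let $\delta>0$ be a rational number with $\delta^e(A^e\cdot Z)>n(e+1)^e$.
Then there is an effective $\bQ$-divisor $B\equiv\delta A$ with $Z\not\subseteq\Supp B$ such that:
\begin{enumerate}
\item $\Delta+B$ is not lc at any $q_i$;
\item for all $0<\varepsilon<1$ and $0\leq c\leq1$,
\[
\Nklt\big((1-\varepsilon)\Delta+cB\big)\subseteq\Nklt\big((1-\varepsilon)\Delta\big)\cup(Z\cap\Supp B).
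\]
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\mu\colon Y'\to Y$ be a log resolution of $\Delta$ carrying a divisor $E$ with $\mu(E)=Z$ and $a(E,\Delta)=0$.
Let $\Xi$ be the union of $\mu^{-1}(\Supp\Delta)$ and the exceptional divisors.
By generic smoothness, there is a dense open subset $Z^\circ$ of the smooth locus of $Z$ with the following property: every point of $Z^\circ$ has a preimage in $E$ at which $E\to Z$ is smooth and through which no other component of $\Xi$ passes.

Take $m\geq2$ sufficiently large and divisible, and put $L=m\delta A$ and $N=m(e+1)$.
Then $\cI_Z\otimes L$ is globally generated, $H^0(Y,L)\to H^0(Z,L)$ is surjective, and the assumption on $\delta$ gives
\[
h^0(Z,L)>n\binom{N+e-1}{e}.
\]
Let $I^\circ\subseteq(Z^\circ)^n\times\bP(H^0(Z,L))$ be the set of tuples $(q'_1,\dots,q'_n,[\sigma'])$ such that $\sigma'$ vanishes to order at least $N$ at each $q'_i$.
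It surjects onto $(Z^\circ)^n$ by the last inequality, so its closure surjects onto $Z^n$.
Choose $\sigma\neq0$ such that $(q_1,\dots,q_n,[\sigma])$ lies in this closure.
Let $s\in H^0(Y,L)$ be a general lift of $\sigma$, and put $B=\frac1m\dv(s)$.

The lifts of $\sigma$ span a linear system with no base point outside $Z$.
By Bertini's theorem, away from $\mu^{-1}(Z)$ the divisor $\mu^*\dv(s)$ is smooth and transverse to all strata of $\Xi$.
Since $c/m<1$, this proves (2).

For (1), choose a linear section $\iota$ of $H^0(Y,L)\to H^0(Z,L)$ with $\iota(\sigma)=s$.
By Theorem~\ref{thm:multiplier}(2), it suffices to show that $\Delta+\frac1m\dv(\iota\sigma')$ is not lc at $q'_i$ for every tuple in $I^\circ$.
At a preimage of $q'_i$ as above, choose local coordinates $w,z_1,\dots,z_{d-1}$ on $Y'$ such that $E=\{w=0\}$ and $z_1,\dots,z_e$ restrict on $E$ to the pullbacks of local coordinates of $Z$ at $q'_i$.
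The pullback of $\iota\sigma'$ lies in the ideal $(w)+(z_1,\dots,z_e)^N$.
Consider the monomial valuation with weight $N$ on $w$ and weight $1$ on $z_1,\dots,z_e$.
Its center on $Y$ is $q'_i$.
As the crepant pullback of $\Delta$ is $E$ near our point, its log discrepancy for $\Delta+\frac1m\dv(\iota\sigma')$ is at most
\[
(N+e)-N-\frac Nm=-1.\qedhere
\]
\end{proof}

\subsection{Weil heights}

Let $K\subseteq\bk$ be a finitely generated field.
Moriwaki \cite{Mor00} extended Weil's height machine from number fields to $K$.
After fixing a big polarization of $K$, it attaches to a projective $K$-variety $Y$ and a class $D\in\Pic(Y)_\bR$ a function $h_D\colon Y(K)\to\bR$, well defined up to $O(1)$.
This assignment is linear in $D$ and compatible with pullbacks.
The height of an effective divisor is bounded below outside its support.
The height of an ample divisor is bounded below, and its sublevel sets in $Y(K)$ are finite (the Northcott property).

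We consider two conditions on a projective variety $V$ of positive dimension.
\begin{itemize}
\item[(V1)] Every nonzero nef class in $\N^1(V)_\bR$ is big.
\item[(V2)] $V$ is smooth, $H^1(V,\cO_V)=0$, and the nef cone of $V$ is spanned by finitely many semiample divisors.
\end{itemize}
Condition (V1) holds for curves, and more generally for varieties of Picard number one.
Condition (V2) holds for smooth Fano varieties and for smooth projective toric varieties.

\begin{lemma}
\label{lemma:northcott}
Let $V$ satisfy \textup{(V1)} or \textup{(V2)}, and let $\nu\colon V'\to V$ be a birational morphism of projective varieties.
Let $D\in\Pic(V')_\bR$ be numerically equivalent to the pullback of a nonzero nef class on $V$.
Then, for every sufficiently large finitely generated field $K$ and every $c\in\bR$, the set $\{q\in V'(K):h_D(q)\leq c\}$ is not Zariski dense in $V'$.
\end{lemma}
\begin{proof}
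We may replace $V'$ by a resolution.
Under (V1), $D$ is big, so it is the sum of an ample and an effective $\bR$-divisor.
The set in question is then finite outside the support of the latter.
Under (V2), we have $\Pic^0(V')=0$.
Hence $D=\sum a_i\varphi_i^*A_i$ is a nonempty sum with $a_i>0$, where each $\varphi_i$ is a nonconstant morphism and $A_i$ is ample on its image.
The set is then contained in finitely many fibers of $\varphi_1$.
\end{proof}

\subsection{Nef eigenclasses and canonical heights}

Let $H$ be a finitely generated abelian group acting on a projective variety $Y$ by automorphisms.
The first result below is a consequence of Birkhoff's Perron--Frobenius theorem \cite{Bir67}, applied to commuting linear maps preserving the nef cone.

\begin{proposition}[{\cite[Proposition~4.1]{DS04}, \cite[Proposition~3.2]{HZ23}}]
\label{prop:eigenclass}
For every $f\in H$, there are a nonzero nef class $\theta\in\N^1(Y)_\bR$ and a character $\chi\colon H\to\bR_{>0}$ such that $g^*\theta=\chi(g)\theta$ for all $g\in H$ and $\chi(f)=\lambda_1(f)$.
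\end{proposition}

The next lemma is the construction of \cite[Lemmas~3.14 and 4.2]{HZ23}.
We include a proof because that paper works over $\Qbar$ and in maximal rank.

\begin{lemma}
\label{lemma:canonical}
Assume that $Y$ is smooth.
Let $f$, $\theta$ and $\chi$ be as in Proposition~\ref{prop:eigenclass}, with $\lambda\coloneqq\lambda_1(f)>1$.
Then $\theta$ has a lift $D\in\Pic(Y)_\bR$ with the following property.
For every sufficiently large finitely generated field $K$, there is a function $\widehat h=h_D+O(1)$ on $Y(K)$ such that $\widehat h\circ g=\chi(g)\,\widehat h$ for all $g\in H$.
\end{lemma}
\begin{proof}
The endomorphism $f^*$ of the abelian variety $\Pic^0(Y)$ is annihilated by its characteristic polynomial.
After embedding a field of definition in $\bC$, the roots of this polynomial are the eigenvalues of $f^*$ on $H^1(Y,\bC)$.
They have modulus at most $\sqrt\lambda$ by \cite[Proposition~5.8]{Din05}.
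So $f^*-\lambda$ is invertible on $\Pic^0(Y)_\bR$, and every class in the $\lambda$-eigenspace of $f^*$ on $\N^1(Y)_\bR$ has a unique lift to the $\lambda$-eigenspace in $\Pic(Y)_\bR$.
Let $D$ be this lift of $\theta$.
As $H$ is abelian, $g^*D$ and $\chi(g)D$ are both such lifts of $\chi(g)\theta$, so they are equal.

Let $K$ be a field of definition for $Y$, $H$ and $D$.
Since $h_D\circ f=\lambda h_D+O(1)$, Tate's telescoping argument shows that $\widehat h=\lim_m\lambda^{-m}h_D\circ f^m$ exists, equals $h_D+O(1)$, and satisfies $\widehat h\circ f=\lambda\widehat h$ (see \cite[Theorem~1.1]{CS93}).
The function $\widehat h\circ g-\chi(g)\widehat h$ is bounded, and composing it with $f$ multiplies it by $\lambda>1$.
Hence it vanishes.
\end{proof}

\section{Construction of invariant subvarieties and positivity of nef classes}
\label{section:construction}

This section is purely geometric, and it applies to subvarieties $V$ of any dimension.
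Given an ultrafilter $\cU$ on a set $S$, we say that a property holds for \emph{almost all} $s\in S$ if it holds on a member of $\cU$.

\subsection{The subvariety generated by an intersection}

A subvariety of an abelian variety generates a translate of an abelian subvariety by repeated addition.
The following setting imitates this situation when only points of an orbit can be added.

\begin{hypothesis}
\label{hyp}
An abelian group $H$ acts on a projective variety $Y$ by automorphisms.
We are given a point $y\in Y$, a subvariety $V\subseteq Y$ of positive dimension, a subset $S\subseteq H$ with $Sy\subseteq V$, an ultrafilter $\cU$ on $S$, and an integer $\ell\geq1$, such that:
\begin{itemize}
\item[(i)] for every closed subset $W\subsetneq V$, one has $sy\notin W$ for almost all $s$;
\item[(ii)] for every closed subset $W\subsetneq Y$, for almost all $s_1$, for almost all $s_2$, \dots, for almost all $s_\ell$, one has $s_1\cdots s_\ell\,y\notin W$.
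\end{itemize}
\end{hypothesis}

In (ii), the set of admissible $s_i$ may depend on $s_1,\dots,s_{i-1}$.

\begin{remark}
\label{rmk:resolution}
By (ii), $Hy$ is Zariski dense in $Y$.
As the singular locus is $H$-invariant, $Hy$ consists of smooth points.
It follows that Hypothesis~\ref{hyp} remains valid when $Y$ is replaced by an equivariant resolution and $V$ by its strict transform.
\end{remark}

\begin{lemma}
\label{lemma:generate}
Let $X$ be a projective variety, $G\leq\Aut(X)$ an abelian group, $x\in X$ a point, and $V\subseteq X$ a subvariety of positive dimension.
Let $\cU$ be an ultrafilter on $R=\{g\in G:gx\in V\}$ such that, for every closed $W\subsetneq V$, one has $gx\notin W$ for almost all $g$.
Then there are $g_0\in R$ and $H\leq G$ such that:
\begin{enumerate}
\item almost all $g\in R$ lie in $g_0H$;
\item for $y=g_0x$, the Zariski closure $Y$ of $Hy$ is irreducible and contains $V$;
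\item Hypothesis~\ref{hyp} holds with $S=g_0^{-1}R\cap H$ and the translate of $\cU$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $V_0=\{x\}$, and let $V_{j+1}$ be the smallest closed subset of $X$ containing $gV_j$ for almost all $g$.
It exists because $X$ is Noetherian.
It is irreducible, by induction, because $\cU$ is an ultrafilter.
We have $V_1=V$, and $\dim V_j$ is nondecreasing.
Choose $\ell\geq1$ with $\dim V_\ell=\dim V_{\ell+1}$.
Then $gV_\ell=V_{\ell+1}$ for almost all $g$.
Let $g_0$ be one such element, and let $H$ be the stabilizer of $V_\ell$ in $G$.
This gives (1).

Put $V'_j=g_0^{1-j}V_j$, so that $V'_0=\{y\}$ and $V'_1=V$.
Since $G$ is abelian, $Y\coloneqq V'_\ell$ is $H$-invariant, and $V'_{j+1}$ is the smallest closed set containing $sV'_j$ for almost all $s\in S$.
In particular, $Y$ contains an $H$-translate of $V$, and hence contains $V$ and $Hy$.
Condition (i) is the assumption on $\cU$.
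If a closed set $W$ does not contain $V'_{j+1}$, then $s^{-1}W$ does not contain $V'_j$ for almost all $s$.
Applying this for $j=\ell-1,\dots,0$ gives (ii), which also shows that $Hy$ is dense in $Y$.
\end{proof}

\subsection{Positivity of nef classes on the translates of a subvariety}

Our aim is the following statement.

\begin{theorem}
\label{thm:positivity}
Under Hypothesis~\ref{hyp}, let $\theta\in\N^1(Y)_\bR$ be a nef class such that $(g^*\theta)|_V\equiv0$ for all $g\in H$.
Then $\theta=0$.
\end{theorem}

By Remark~\ref{rmk:resolution}, we may assume for the rest of this section that $Y$ is smooth.
Let $d=\dim Y$, and embed $Y$ in a projective space by a very ample divisor $A$.
Hypersurfaces and degrees of subvarieties refer to this embedding.
For $\xi\in\N^1(Y)_\bR$, put
\[
\deg_V\xi=\xi\cdot A^{\dim V-1}\cdot V.
\]

\begin{lemma}
\label{lemma:bounded}
There is an integer $b\geq1$ with the following property.
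If $\Delta$ is an effective $\bQ$-divisor with $\deg_V\Delta\leq1$ and $V\not\subseteq\Nklt(\Delta)$, then some hypersurface of degree $b$ contains $V\cap\Nklt(\Delta)$ but not $V$.
\end{lemma}
\begin{proof}
Fix a bounded set $\Pi\subset\N^1(Y)_\bR$ such that every class becomes integral after adding a suitable element of $\Pi$.
Fix $a$ such that every class in $aA+\Pi$ is ample.
Given $\Delta$, choose an integral divisor $M\equiv\Delta+aA+\xi$ with $\xi\in\Pi$.
By Theorem~\ref{thm:multiplier}(1), some member of $|K_Y+dA+M|$ contains $\Nklt(\Delta)$ but not $V$.
Its intersection with $V$ is empty or of pure dimension $\dim V-1$, and has degree at most
\[
1+\deg_V\big(K_Y+(d+a)A\big)+\sup_{\xi\in\Pi}\deg_V\xi .
\]
Any positive integer $b$ exceeding this number has the required property.
\end{proof}

We will apply this lemma to pullbacks $g^*\Delta$.
In this way one constant $b$ serves for all the translates $gV$, although their degrees need not be bounded.

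\begin{definition}
A finite subset $T\subseteq S$ is \emph{large} if every hypersurface of degree $b$ containing $Ty$ contains $V$.
Given a finite set $T\subseteq S$, a nonempty set of tuples $\Sigma\subseteq T^\ell$ is \emph{thick} if, for every $(t_1,\dots,t_\ell)\in\Sigma$ and every $i$, the set
\[
\{t\in T:(t_1,\dots,t_{i-1},t,t_{i+1},\dots,t_\ell)\notin\Sigma\}
\]
is not large.
\end{definition}

For $U\in\cU$, the set $Uy$ is dense in $V$ by (i).
Since the forms of degree $b$ make up a finite-dimensional space, every member of $\cU$ contains a large subset.

\begin{lemma}
\label{lemma:grid}
For every integer $r\geq1$, there is a nonempty finite set $T\subseteq S$ with the following property.
Let $z\in Hy$, let $\Sigma\subseteq T^\ell$ be thick, and let $Z\subsetneq Y$ be a subvariety containing $t_1\cdots t_\ell\,z$ for all $(t_1,\dots,t_\ell)\in\Sigma$.
Then $\deg Z>r$.
\end{lemma}
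\begin{proof}
Call a nonempty finite set $\Theta\subseteq S^\ell$ a \emph{tree} if, for each $0\leq i<\ell$ and each initial segment $(t_1,\dots,t_i)$ of an element of $\Theta$, the coordinates $t_{i+1}$ that follow it in elements of $\Theta$ form a large set.
Let $P$ be the projective space of divisors $Q$ cut out on $Y$ by hypersurfaces of degree $r$ not containing $Y$.
Each tree defines an open subset
\[
U_\Theta=\{(z,Q)\in Y\times P: t_1\cdots t_\ell\,z\notin Q\text{ for all }(t_1,\dots,t_\ell)\in\Theta\}.
\]
These open sets cover $Hy\times P$.
Indeed, given $(hy,Q)$, apply (ii) to $h^{-1}Q$ and choose a large subset of the admissible elements at each step.
Since $Y\times P$ is Noetherian, finitely many trees suffice to cover $Hy\times P$.
Let $T$ be the set of all coordinates of their elements.

A thick set $\Sigma\subseteq T^\ell$ meets every tree $\Theta\subseteq T^\ell$.
To see this, start from any element of $\Sigma$.
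If its first $i$ coordinates form an initial segment of an element of $\Theta$, then the possible next coordinates in $\Theta$ form a large set.
By thickness, one of them can be substituted for the $(i+1)$-st coordinate without leaving $\Sigma$.
After $\ell$ steps we reach an element of $\Sigma\cap\Theta$.

Consequently, no $Q\in P$ contains all the points $t_1\cdots t_\ell\,z$ with $(t_1,\dots,t_\ell)\in\Sigma$.
On the other hand, every proper subvariety of $Y$ of degree at most $r$ lies in some $Q\in P$.
\end{proof}

We now build finite configurations of points and of translates of $V$ at $d$ successive scales.
For $T\subseteq H$, let $T^{(j)}\subseteq H$ be the set of products of $j$ elements of $T$, with $T^{(0)}=\{\id\}$.
Start with $F_{-1}=\{\id\}$ and $\Lambda_{-1}=\varnothing$.
For $e=0,\dots,d-1$ in turn, choose a rational number $0<\delta_e\leq1$ and an integer $r_e$ such that
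\begin{equation}
\label{eq:constants}
\delta_e\deg_V(g^*A)\leq2^{-e}\ \text{ for all }g\in\Lambda_{e-1},
\qquad
r_e\geq|F_{e-1}|\,(d/\delta_e)^d.
\end{equation}
Let $T_e$ be the set given by Lemma~\ref{lemma:grid} for $r=r_e$, and define finite subsets of $H$ by
\[
F_e=T_e^{(\ell)}F_{e-1},
\qquad
\Lambda_e=T_e^{(\ell-1)}F_{e-1}\ \cup\ T_e^{(\ell)}\Lambda_{e-1}.
\]

\begin{proposition}
\label{prop:descent}
Let $0\leq e\leq d-1$.
No effective $\bQ$-divisor $\Delta$ on $Y$ satisfies all of the following conditions:
\begin{itemize}
\item[$(\mathrm a_e)$] $\deg_V(g^*\Delta)<2^{-e}$ for all $g\in\Lambda_e$;
\item[$(\mathrm b_e)$] $F_ey\subseteq\Nklt(\Delta)$, and $\Delta$ is lc at some point of $F_ey$;
\item[$(\mathrm c_e)$] $\Nklt(\Delta)$ has dimension at most $e$ at every point of $F_ey$ where $\Delta$ is lc.
\end{itemize}
\end{proposition}
\begin{proof}
We argue by induction on $e$.
Suppose that $\Delta$ satisfies the three conditions.
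Apply Lemma~\ref{lemma:tie} to $F_ey$ to obtain $\Omega$, $Z$ and $\Gamma$.
Since $Z\subseteq\Nklt(\Delta)$ passes through a point of $F_ey$ where $\Delta$ is lc, we have $\dim Z\leq e<d$.
Put $\Delta_1=\Delta+\eta\Gamma$, with $\eta>0$ so small that $\Delta_1$ still satisfies $(\mathrm a_e)$.
For all sufficiently small $\varepsilon>0$,
\begin{equation}
\label{eq:dichotomy}
(1-\varepsilon)\Delta_1\text{ is klt at every point of }\Omega\text{ and lc at no point of }F_ey\setminus\Omega.
\end{equation}
Write one point of $\Omega$ as $uwy$, with $u\in T_e^{(\ell)}$ and $w\in F_{e-1}$.

We first show that $Z'\coloneqq u^{-1}Z$ has degree greater than $r_e$.
Consider the nonempty set
\[
\Sigma=\{(t_1,\dots,t_\ell)\in T_e^\ell: t_1\cdots t_\ell\,wy\in\Omega\}.
\]
Fix $(t_1,\dots,t_\ell)\in\Sigma$ and an index $i$, and put $g=w\prod_{j\neq i}t_j\in\Lambda_e$.
Since $H$ is abelian, the tuple obtained by replacing $t_i$ with $t\in T_e$ corresponds to the point $gty\in F_ey$.
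The divisor $\Delta_g=(1-\varepsilon)g^*\Delta_1$ satisfies $\deg_V\Delta_g\leq1$.
By \eqref{eq:dichotomy}, it is klt at $t_iy\in V$, while $ty\in V\cap\Nklt(\Delta_g)$ whenever $gty\notin\Omega$.
Lemma~\ref{lemma:bounded} shows that the set of such $t$ is not large.
Thus $\Sigma$ is thick.
For $z=u^{-1}wy\in Hy$, the subvariety $Z'$ contains $t_1\cdots t_\ell\,z$ for every tuple in $\Sigma$.
So $\deg Z'>r_e\geq1$ by Lemma~\ref{lemma:grid}.
In particular, $Z'$ is not a point.
For $e=0$ this is already a contradiction.

Now let $e\geq1$.
We cut down $Z'$, keeping only the smaller configuration $F_{e-1}y$.
Put
\[
\Delta_2=u^*\Delta_1,\qquad \Omega'=u^{-1}\Omega\cap F_{e-1}y .
\]
Then $Z'$ is an lc center of $\Delta_2$, and $wy\in\Omega'\subseteq Z'$.
With $e'=\dim Z'$, we have $1\leq e'\leq d-1$, and \eqref{eq:constants} gives
\[
\delta_e^{e'}\deg Z'>|F_{e-1}|\,d^d\geq|\Omega'|\,(e'+1)^{e'}.
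\]
Let $B\equiv\delta_eA$ be the divisor given by Lemma~\ref{lemma:cut} for $\Delta_2$, $Z'$ and the points of $\Omega'$.
Fix $\varepsilon>0$ so small that \eqref{eq:dichotomy} holds and $(1-\varepsilon)\Delta_2+B$ is lc at no point of $\Omega'$.
Since $uF_{e-1}\subseteq F_e$, the divisor $(1-\varepsilon)\Delta_2$ is klt at every point of $\Omega'$ and lc at no other point of $F_{e-1}y$.
For $q\in\Omega'$, let $c_q$ be the largest number such that $(1-\varepsilon)\Delta_2+c_qB$ is lc at $q$.
It is rational and lies in $(0,1)$.
Put
\[
c=\max_{q\in\Omega'}c_q,\qquad\Delta'=(1-\varepsilon)\Delta_2+cB.
\]

By the choice of $c$, the divisor $\Delta'$ satisfies $(\mathrm b_{e-1})$.
A point of $F_{e-1}y$ at which $\Delta'$ is lc must lie in $\Omega'$.
Near such a point, Lemma~\ref{lemma:cut}(2) shows that $\Nklt(\Delta')$ is contained in $Z'\cap\Supp B$, which has dimension at most $e-1$.
This is $(\mathrm c_{e-1})$.
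Finally, for $g\in\Lambda_{e-1}$ we have $ug\in\Lambda_e$, and hence
\[
\deg_V(g^*\Delta')=(1-\varepsilon)\deg_V\big((ug)^*\Delta_1\big)+c\,\delta_e\deg_V(g^*A)<2^{-e}+2^{-e}.
\]
This is $(\mathrm a_{e-1})$, and we have contradicted the inductive hypothesis.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:positivity}]
Suppose that $\theta\neq0$.
Since $\theta$ is nef, we have $\theta\cdot A^{d-1}>0$.
Choose $\delta>0$ such that $\delta\deg_V(g^*A)<2^{1-d}$ for all $g\in\Lambda_{d-1}$.
For $t>0$, the class $t\theta+\delta A$ is ample, and
\[
\deg_Vg^*(t\theta+\delta A)=\delta\deg_V(g^*A),
\qquad
(t\theta+\delta A)^d\geq t\,\delta^{d-1}(\theta\cdot A^{d-1}).
\]
Taking $t$ large and then passing to a nearby rational class, we obtain an ample $\bQ$-divisor $L$ with
\[
\deg_V(g^*L)<2^{1-d}\ \text{ for all }g\in\Lambda_{d-1},
\qquad
L^d>|F_{d-1}|\,d^d.
\]
Counting sections of large multiples of $L$ gives an effective $\bQ$-divisor $\Delta_0\equiv L$ with multiplicity at least $d$ at every point of $F_{d-1}y$.
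Its log canonical thresholds at these points lie in $(0,1]$; let $c$ be the largest of them.
Then $c\Delta_0$ satisfies $(\mathrm a_{d-1})$ and $(\mathrm b_{d-1})$, and $(\mathrm c_{d-1})$ holds trivially.
This contradicts Proposition~\ref{prop:descent}.
\end{proof}

\section{Canonical heights and intersections with orbits}
\label{section:heights}

We now combine Theorem~\ref{thm:positivity} with the heights of Lemma~\ref{lemma:canonical}.

\begin{proposition}
\label{prop:zero-entropy}
Under Hypothesis~\ref{hyp}, suppose that $H$ is finitely generated and that $V$ satisfies \textup{(V1)} or \textup{(V2)}.
Then $H$ has zero entropy on $Y$.
\end{proposition}
\begin{proof}
Let $\mathcal X$ be the set of characters that arise in Proposition~\ref{prop:eigenclass} from elements $f\in H$ of positive entropy on $Y$.
It is finite, since eigenvectors with distinct characters are linearly independent.
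Suppose that it is nonempty.

Let $\pi\colon Y'\to Y$ be an equivariant resolution, and let $V'$ be the strict transform of $V$.
By Remark~\ref{rmk:resolution}, we may regard $Hy$ as a subset of $Y'$.
Fix $\chi\in\mathcal X$, with nef eigenclass $\theta\neq0$.
If $\theta|_V\equiv0$, then $(g^*\theta)|_V=\chi(g)\theta|_V\equiv0$ for all $g\in H$, contrary to Theorem~\ref{thm:positivity}.
So $\theta|_V$ is a nonzero nef class.

Apply Lemma~\ref{lemma:canonical} to $\pi^*\theta$.
This gives $D\in\Pic(Y')_\bR$ and a height $\widehat h$ on $Y'(K)$, where we take $K$ so large that $Hy\subseteq Y'(K)$ and Lemma~\ref{lemma:northcott} applies to $D|_{V'}$.
By that lemma, the points $q\in V'(K)$ with $\widehat h(q)\leq|\widehat h(y)|$ are not Zariski dense in $V'$.
By (i), for almost all $s\in S$ we therefore have
\[
\chi(s)\,\widehat h(y)=\widehat h(sy)>|\widehat h(y)|,
\]
and so $\chi(s)>1$.

As $\mathcal X$ is finite, there is one element $s\in S$ with $\chi(s)>1$ for all $\chi\in\mathcal X$.
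This element has positive entropy, and hence so does $s^{-1}$.
By Proposition~\ref{prop:eigenclass}, some $\chi\in\mathcal X$ satisfies $\chi(s)^{-1}=\lambda_1(s^{-1})>1$, a contradiction.
Thus $\mathcal X$ is empty, which means that $H$ has zero entropy on $Y$.
\end{proof}

We can now prove the general form of the main theorem.

\begin{theorem}
\label{thm:A-full}
Let $X$ be a projective variety, $G\leq\Aut(X)$ a finitely generated abelian group, and $x\in X$ a point.
Let $V\subseteq X$ be a subvariety of positive dimension satisfying \textup{(V1)} or \textup{(V2)}.
Then there are a closed subset $W\subsetneq V$, elements $g_1,\dots,g_m\in G$ with $g_ix\in V$, and subgroups $H_1,\dots,H_m\leq G$, with $m\geq0$, such that:
\begin{enumerate}
\item $\{g\in G:gx\in V\setminus W\}\subseteq g_1H_1\cup\dots\cup g_mH_m$;
\item the Zariski closure $Y_i$ of $H_ig_ix$ is irreducible and contains $V$;
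\item $H_i$ has zero entropy on $Y_i$.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $R=\{g\in G:gx\in V\}$, and consider two kinds of subsets of $R$.
The first consists of the sets $\{g\in G:gx\in W\}$ with $W\subsetneq V$ closed.
The second consists of the sets $R\cap g_0H$, where $g_0\in R$ and the pair $(g_0,H)$ satisfies (2) and (3).
The theorem asserts that finitely many sets of these two kinds cover $R$.

If they do not, then their complements have the finite intersection property, so some ultrafilter $\cU$ on $R$ contains no set of either kind.
As it contains no set of the first kind, Lemma~\ref{lemma:generate} applies.
It yields a pair $(g_0,H)$ satisfying (2), with $R\cap g_0H\in\cU$, for which Hypothesis~\ref{hyp} holds.
The group $H$ is finitely generated, so the pair also satisfies (3) by Proposition~\ref{prop:zero-entropy}.
Thus $\cU$ contains a set of the second kind, a contradiction.
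\end{proof}

The following example, of the kind studied in \cite{GTZ11,SY14}, shows that the subsystems of zero entropy cannot be omitted from the conclusion.

\begin{example}
\label{ex:parabola}
Let $E$ be an elliptic curve and $p\in E$ a point of infinite order.
The automorphisms
\[
f_1(u,v)=(u+p,\,v+u),\qquad f_2(u,v)=(u,\,v-p)
\]
of $E\times E$ commute and generate a group of zero entropy.
We have
\[
f_1^mf_2^n(0,0)=\Big(mp,\ \Big(\tfrac{m(m-1)}2-n\Big)p\Big).
\]
This point lies on the curve $E\times\{0\}$ exactly when $n=m(m-1)/2$.
The set of such $(m,n)$ is infinite and is not a finite union of cosets.

Next, let $\varphi$ be a group automorphism of positive entropy of an abelian surface $J$.
The maps $f_1\times\varphi\times\id$ and $f_2\times\id\times\varphi$ generate a group $\bZ^2$ whose nontrivial elements all have positive entropy on $E^2\times J^2$.
The orbit of the origin has the same return set to the curve $E\times\{0\}$.
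So the hypothesis of Corollary~\ref{cor:finite} cannot be weakened to positive entropy on $X$ alone.
\end{example}

The last orbit is not Zariski dense, and our argument leaves the following case open.

\begin{question}
Suppose that every nontrivial element of $G$ has positive entropy on $X$ and that $Gx$ is Zariski dense in $X$.
Does $Gx$ meet every curve in a finite set?
\end{question}

\subsection{Proofs of Theorem~\ref{thm:A} and Corollaries~\ref{cor:finite} and \ref{cor:cases}}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
A curve satisfies (V1), and its proper closed subsets are finite.
Apply Theorem~\ref{thm:A-full} with $V=C$, and put $x_i=g_ix$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:finite}]
Suppose that $C\cap Gx$ is infinite.
Then $m\geq1$ in Theorem~\ref{thm:A}.
Since $Y_1$ contains $C$, it has positive dimension and $H_1$ is nontrivial.
Write $x_1=g_1x$.
As $G$ is abelian, $g_1^{-1}Y_1$ is an $H_1$-invariant subvariety through $x$, and it is equivariantly isomorphic to $Y_1$.
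So $H_1$ has zero entropy on it, contrary to the hypothesis.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cases}]
For (1) and (2), we check the hypothesis of Corollary~\ref{cor:finite}.
Suppose that $g\neq\id$ has zero entropy on an invariant subvariety $Y$ of positive dimension through $x$.

By \cite{Bir67}, the closed cone of curves of $Y$ contains a class $\gamma\neq0$ with $g_*\gamma=\gamma$.
Then $(g^*L-L)\cdot\gamma=0$ for every line bundle $L$, so $g$ is not amplified.
This settles (1).

For (2), lift $x$ to a point $x'$ of an equivariant resolution of $Y$.
The arithmetic degree of a point under an endomorphism of a normal projective variety is $1$ or the modulus of an eigenvalue on the N\'eron--Severi space \cite[Theorem~3]{KS16}.
Hence $\alpha_g(x)\leq\alpha_g(x')=1$, contrary to the assumption.

In case (3), Hu and Zhong \cite[Theorem~4.3 and Corollary~4.4]{HZ23} construct a proper closed subset outside which the following alternative holds.
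Either $x$ is periodic under every element of $G$, or $\alpha_g(x)=\lambda_1(g)>1$ for every $g\neq\id$.
In the first case $Gx$ is finite, and in the second case (2) applies.
\end{proof}

\end{document}
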